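# The query complexity of locally decodable codes for insertions and deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known locally decodable codes (LDCs) for a constant fraction of insertions and deletions locate their symbols by an adaptive binary search. Gupta (STOC 2024) conjectured that a non-adaptive decoder needs Ω(k) queries to recover one bit of a k-bit message. We disprove this conjecture with binary codes that are non-adaptively decodable from $2^{O(\sqrt{\log k\log\log k})}$ queries.

We also nearly determine the trade-off with the block length $n$. From quasi-polynomial length up to $\log n=2^{\sqrt{\log k}}$, the optimal number of non-adaptive queries lies between $k^{\Omega(1/\log\log n)}$ and $k^{O(\log\log\log n/\log\log n)}$. The lower bound is exponentially larger than the previous one.

For adaptive decoders, $\Omega(\log k)$ queries are necessary unless $n\ge\exp(k^{\Omega(1/\log\log k)})$, and $\Omega((\log k)^{1/3})$ queries are necessary at every length. The least possible locality is therefore $(\log k)^{\Theta(1)}$. All the lower bounds hold for deletions alone.

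## 1. Introduction

Let $\mathrm{ED}(y,z)$ be the least number of insertions and deletions that turn $y$ into $z$. A map $C:\{0,1\}^k\to\{0,1\}^n$ is a *$(q,\delta,\varepsilon)$ insdel LDC* if it has a randomized decoder with the following property. Given $i\in[k]$, the length of $y$, and $q$ queries to a word $y$ with $\mathrm{ED}(y,C(x))\le\delta n$, the decoder outputs $x_i$ with probability at least $1/2+\varepsilon$.

The code is a *deletion LDC* if this is required only when $y$ is a subsequence of $C(x)$. It is *non-adaptive* if the query positions do not depend on the answers. Throughout, $0<\delta,\varepsilon\le1/2$, $n\ge2$, and logarithms are binary. In informal statements $\delta$ and $\varepsilon$ are constants. We count queries and make no claims about running time.

### Previous results

* Ostrovsky and Paskin-Cherniavsky [OP15] and Block, Blocki, Grigorescu, Kulkarni and Zhu [BBGKZ20] compile Hamming LDCs into insdel LDCs using binary search. This gives polynomial length with $\mathrm{polylog}(k)$ adaptive queries. The latter paper conjectured that constant locality is impossible.
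* Blocki, Cheng, Grigorescu, Li, Zheng and Zhu [BCGLZZ21] proved $k\le(q\log n)^{O(q)}$. At polynomial or quasi-polynomial length this gives $q=\Omega(\log k/\log\log k)$, for adaptive and non-adaptive decoders alike.
* Gupta [Gup24] proved the conjecture of [BBGKZ20]: $k$ is bounded by a function of $q$, whatever $n$ is. The theorem states no rate of growth. Gupta further conjectured that non-adaptive deletion LDCs of any length need $q=\Omega(k)$ [Gup24, Conjecture 1.2].

### New results

**Theorem 1.** There is a constant $C_0$ such that, for all large $k$ and all $L\ge(\log k)^{C_0}$, there is a non-adaptive $(q,10^{-4},0.4)$ insdel LDC of length $n\le2^L$ with
$$\log q=O\Big(\log L+\frac{\log k\,\log\log L}{\log L}\Big).$$

Taking $\log L=\sqrt{\log k\log\log k}$ gives $q=2^{O(\sqrt{\log k\log\log k})}$, so Gupta's conjecture is false.

**Theorem 2.** Every non-adaptive $(q,\delta,\varepsilon)$ deletion LDC satisfies
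$$k\le\varepsilon^{-4}(\delta^{-1}\log n)^{O(\log 2q)}.$$
For adaptive decoders the same bound holds with an extra factor $16^q$.

Together the two theorems determine the non-adaptive trade-off up to a factor $\log\log L$ in the exponent.

**Corollary 3.** Fix $\delta=10^{-4}$ and $\varepsilon=0.4$, and let $(\log k)^{C_0}\le L\le2^{\sqrt{\log k}}$. The least locality $q^*$ of a non-adaptive insdel LDC, or deletion LDC, of length at most $2^L$ satisfies
$$k^{\Omega(1/\log L)}\le q^*\le k^{O(\log\log L/\log L)}.$$

At polynomial length, Theorem 2 raises the non-adaptive lower bound from $\Omega(\log k/\log\log k)$ to $2^{\Omega(\log k/\log\log k)}$. So the adaptivity in the known compilers is unavoidable. For adaptive decoders it gives $q=\Omega(\log k)$ whenever $\log\log n\le c\log k/\log\log k$, for a small constant $c>0$.

The last theorem makes no assumption on the length.

**Theorem 4.** Every $(q,\delta,\varepsilon)$ deletion LDC, adaptive or not, satisfies $k\le2^{O_{\delta,\varepsilon}(q^3)}$.

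Thus the polylogarithmic locality of [OP15, BBGKZ20] is optimal up to the exponent, however long the code is allowed to be.

Sections 2, 3 and 4 prove the three theorems. They are independent, and each has its own notation.

## 2. Decoding without adaptivity

At a random scale, the alignment between the received word and the codeword is almost affine. A decoder can try every possible slope, and so can query a generalized arithmetic progression in the codeword, up to small errors. It cannot choose where the progression starts. We therefore encode each message bit so that it is addressed by the *differences* of a progression, and we superimpose copies of this encoding at many scales.

### 2.1 Readers

A *word of period $N$* over $\Sigma$ is an $N$-periodic map $c:\mathbb Z\to\Sigma$. For real $z$ write $c(z)=c(\lfloor z\rfloor)$. A *warp* is a continuous piecewise linear map $\psi:\mathbb R\to\mathbb R$ with slopes in $[1/2,2]$ and $\psi(p+N)=\psi(p)+N$.

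A *reader* is a randomized procedure that takes $p\in\mathbb R/N\mathbb Z$ and returns an element of $\Sigma\cup\{\bot\}$. It uses fresh randomness in every call. Relative to $c$ and $\psi$, an answer *scores* $1$ if it equals $c(\psi(p))$, scores $0$ if it is $\bot$, and scores $-1$ otherwise. The reader has *quality $\sigma_0$ for $c$* if, for some warp, its expected score at a uniform $p$ is at least $\sigma_0$. The warp is used only in the analysis.

The first lemma turns a received word into a reader. It uses an inner code in the style of [SZ99] and the locally good positions of [EGS75, BBGKZ20].

**Lemma 5.** For each $s\ge1$ there is a map $\mathrm{In}:\{0,1\}^s\to\{0,1\}^{O(s)}$ with the following property. Let $c$ have period $N$, and let $w=\mathrm{In}(c(0))\cdots\mathrm{In}(c(N-1))$ have length $n$. Query access to any $y$ with $\mathrm{ED}(y,w)\le10^{-4}n$ gives a reader of quality $0.9$ for $c$. Each call makes $O(s)$ non-adaptive queries.

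*Proof.* Two independent uniform strings of length $\ell$ have a common subsequence of length $0.98\ell$ with probability at most
$$\binom{\ell}{0.02\ell}^2 2^{-0.98\ell}\le2^{-\ell/2}.$$
Choose a multiple $\ell=O(s)$ of $100$ with $4^s(100\ell)^2<2^{\ell/2}$. By a union bound, there is a map $\mathrm{In}$ into $\{0,1\}^{100\ell}$ such that no two length-$\ell$ substrings of encodings of distinct symbols have a common subsequence of length $0.98\ell$.

Truncate or pad $y$ to length $n$. Write an optimal alignment of $y$ with $w$ as a sequence of columns. Each column is either a match or an *error*, meaning an insertion or a deletion. There are at most $2\cdot10^{-4}n$ errors.

Call a column *good* if every interval of columns containing it has at most a $1/100$ fraction of errors. The bad columns are covered by intervals with a larger fraction. A minimal such cover has multiplicity at most two. So there are at most $200\cdot2\cdot10^{-4}n=0.04n$ bad columns.

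Regard each bit as a unit interval. Good columns are matches, and on each of them we let $\psi$ translate the bit of $y$ onto the bit of $w$. A maximal run of $b$ bad columns is adjacent to a good column, so it contains at most $(b+1)/100\le b/50$ errors. Its lengths in $y$ and in $w$ therefore both lie in $[0.98b,b]$, and we let $\psi$ be linear on it. Rescaling by $100\ell$ and extending periodically gives a warp.

The reader queries the $\ell$ bits of $y$ that start at the given position, treating bits past the end as $0$. It returns a symbol whose encoding has a length-$\ell$ substring sharing a subsequence of length $0.99\ell$ with these bits. If there is none, it returns $\bot$. By the choice of $\mathrm{In}$, at most one symbol qualifies.

Suppose the position lies in a good column, and the $\ell$ bits of $w$ starting in that column lie in one inner block. The next $\ell$ columns contain at least $0.99\ell$ matches, so the answer is correct. This happens with probability at least $1-0.04-0.01$, which gives quality $0.9$. ∎

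The main step stores $d^{d^2}$ words in one word, at a cost that is polynomial in $d^d$.

**Lemma 6.** Let $d\ge2$, $0<\tau<1$ and $K=d^{d^2}$. There are integers $P\le(d^d/\tau)^{C_1}$ and $B\le2^P$, where $C_1\ge1$ is an absolute constant, with the following property. For all $s$ and $N$, there is an encoding of $K$ words $c_1,\dots,c_K$ of period $N$ over $\{0,1\}^s$ by one word $c$ of period $NB$ over $\{0,1\}^{Ps}$. Given $i$ and a reader of quality $\sigma_0$ for $c$, one can simulate a reader of quality $\sigma_0-\tau$ for $c_i$. Each simulated call makes at most $P$ non-adaptive calls.

*Proof of Theorem 1.* Put $C_0=8C_1$, and let $d$ be the largest integer with $d^d\le L^{1/(4C_1)}$. Put
$$g=\lceil\log k/(d^2\log d)\rceil,\qquad \tau=1/(10g).$$
For large $k$ we have $1/\tau\le L^{1/(4C_1)}$, and hence $P\le\sqrt L$.

Pad the message to $K^g$ bits, and regard each bit as a word of period $1$. Apply Lemma 6 to groups of $K$ words, and repeat for $g$ levels. The result is one word of period $B^g$ over $\{0,1\}^{P^g}$. Encode it by Lemma 5. The length is $O((BP)^g)\le2^L$.

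The two lemmas give a non-adaptive reader of quality $0.9-g\tau=0.8$ for any message bit, using $q=O(P^{2g})$ queries. Call it at a uniform point and replace $\bot$ by a random bit. The output is correct with probability at least $0.9$.

Finally, $d\log d=\Theta(\log L)$. Hence $\log q=O(g\log L)=O(\log L+(\log k)/d)$, where $d=\Theta(\log L/\log\log L)$. ∎

*Remark.* Take $g=1$, $\tau=0.1$, a large constant $d$, and $s=\lceil k/K\rceil$. Then $n=O_d(k)$ and $q\le d^{O(d)-d^2}k$ for large $k$. So for every $\eta>0$, there are even constant-rate codes with at most $\eta k$ non-adaptive queries and $\delta=10^{-4}$.

It remains to prove Lemma 6.

### 2.2 A code addressed by differences

Put $D=d(d-1)$ and $T=(d+2)(D+1)$, and fix a prime $M\in[dT,2dT]$. For an integer $u$, let $\mathrm{dig}(u)\in\mathbb F_M^{d+1}$ list the base-$M$ digits of $u\bmod M^{d+1}$, least significant first.

Let $V=\{0,\dots,d-1\}^d$. For $v\in V$ put
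$$\bar v=1+v_1M+\dots+v_dM^d,$$
so that $\mathrm{dig}(\bar v)=(1,v)$. Let $E_v$ be a homogeneous polynomial of degree $D$ in $d+1$ variables with $E_v(1,v')=\mathbf 1[v=v']$ for $v'\in V$. It is obtained by homogenizing a product of Lagrange polynomials.

Identify $[K]$ with $V^d$. A *table* is a family $(a_i)_{i\in V^d}$ with $a_i\in\{0,1\}^s\subseteq\mathbb F_M^s$. It defines a function $\Phi:\mathbb Z^d\to\mathbb F_M^s$ by
$$\Phi(u_1,\dots,u_d)=\sum_{i=(v^1,\dots,v^d)}a_i\prod_{j=1}^dE_{v^j}(\mathrm{dig}(u_j)).$$
This is a tensor power of a homogeneous Reed–Muller code.

For $i=(v^1,\dots,v^d)$, an *$i$-grid* is a family of points $u(t)\in\mathbb Z^d$, indexed by $t\in\{0,\dots,T-1\}^d$, of the form
$$u_j(t)=b_j(t_{j+1},\dots,t_d)+t_j\bar v^j.$$
Here the $b_j$ are arbitrary integer-valued functions.

**Lemma 7.** If the functions $\Phi$ of two tables agree on an $i$-grid, then the tables have the same entry $a_i$.

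*Proof.* Consider a progression $b+t\bar v$ with $0\le t<T$. For $0\le j\le d$, a step carries out of digit $j$ exactly when the residue modulo $M^{j+1}$ wraps around. That residue grows by at most $dM^j$ per step. Since $dT\le M$, it wraps at most once.

Hence at most $d+1$ steps involve a carry, and some $D+1$ consecutive terms have no carry between them. Their digit vectors form a progression with difference $(1,v)$. For a homogeneous $E$ of degree $D$, the $D$-th finite difference along this progression is $D!\,E(1,v)$. Also $D!\ne0$ in $\mathbb F_M$. So one linear combination of the values $E(\mathrm{dig}(b+t\bar v))$ equals $E(1,v)$ for every such $E$.

For each fixed $(t_2,\dots,t_d)$, apply this combination in $t_1$. This replaces the first argument of the polynomial by $(1,v^1)$ and leaves the other arguments unchanged. Continue with $t_2,\dots,t_d$. The result is $a_i$, expressed as a linear combination of values on the grid, with coefficients that do not depend on the table. ∎

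### 2.3 Most scales are flat

The next lemma is an elementary form of quantitative differentiation (compare [Dor85]). Fix an integer $W\ge2$. For a function $f$, put
$$f_r(p)=W^{-r}\int_0^{W^r}f(p+t)\,dt.$$

**Lemma 8.** Let $f$ be a measurable function on a circle with $|f|\le2$. Put
$$\omega_r(f)=\sup_{|\Delta|\le W^{r+d+1}}\|f_r(\cdot+\Delta)-f_r\|_2,$$
where the norm uses the uniform probability measure. For uniform $r\in[W]$ we have $\mathbb E\,\omega_r(f)=O(\sqrt{d/W})$.

*Proof.* At frequency $\xi$, the map $f\mapsto f_r(\cdot+\Delta)-f_r$ has a multiplier of absolute value at most
$$2\pi\min\{1,\ (W^r|\xi|)^{-1},\ W^{r+d+1}|\xi|\}.$$
For each $\xi$, the squares of these bounds sum over $r$ to $O(d)$. By Parseval, $\sum_r\omega_r(f)^2=O(d)$. Now apply Cauchy–Schwarz. ∎

### 2.4 Proof of Lemma 6

Put
$$H=TM^{d+1},\qquad\gamma=\frac1{16H},\qquad\mathcal M=\gamma\mathbb Z\cap[1/2,2],\qquad A=|\mathcal M|T^d.$$
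Let $W=\lceil C_2dA^4H^2/\tau^4\rceil$ for a large absolute constant $C_2$, and let $B=W^{W+d+2}$. Note that $W=(d^d/\tau)^{O(1)}$.

**Encoding.** Block $b$ of $c$ has length $B$ and encodes the table $(c_i(b))_i$. Let $\Phi$ be the function of that table. For an offset $z\in[0,B)$ and $r\in[W]$, put
$$U^r(z)=\big(\lfloor z/W^{r+1}\rfloor,\dots,\lfloor z/W^{r+d}\rfloor\big).$$
The symbol at offset $z$ consists of $W$ *tracks*. Track $r$ contains $U^r(z)\bmod M^{d+1}$ and the $3^d$ values $\Phi(U^r(z)+e)$ for $e\in\{-1,0,1\}^d$. Since $\Phi$ depends only on residues modulo $M^{d+1}$, each track is a list of labelled evaluations of $\Phi$.

**Decoding.** Let $i=(v^1,\dots,v^d)$. On input $p_0$, put $p=Bp_0$ and do the following.

1. Choose $r\in[W]$ uniformly. For $t\in\{0,\dots,T-1\}^d$ put $\Delta_t=\sum_jt_j\bar v^jW^{r+j}$. The $A$ *anchors* are the points $p+\mu\Delta_t$ with $\mu\in\mathcal M$.
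2. For each anchor $p'$, call the given reader at $W$ independent uniform points of the *window* $[p',p'+W^r]$.
3. At each anchor, define the *margin* of a possible value of track $r$. It is the fraction of answers having that value in track $r$, minus the fraction having a different value. Answers $\bot$ count for neither. Choose a *winner* of largest margin.
4. Let $\kappa$ be the smallest margin of a winner, or $0$ if that is negative. With probability $\kappa$, output entry $i$ of some table consistent with all the winners, if such a table exists. In every other case output $\bot$.

The last two steps are a form of generalized minimum distance decoding [For66]. The $AW$ calls are non-adaptive. The number of calls, the growth in symbol length, and $\log B$ are all $(d^d/\tau)^{O(1)}$, as required.

**Three likely events.** Let $\psi$ be the warp of the given reader, and let $\sigma(p)$ be that reader's expected score at $p$. We analyse the new reader with the warp $p_0\mapsto\psi(Bp_0)/B$. Its correct answer is then entry $i$ of the table of the block containing $\psi(p)$.

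Take $p_0$ uniform, so that $p$ is uniform too. All windows lie in $[p,p+W^{r+d+1}]$. Put $\lambda=(\psi')_r(p)\in[1/2,2]$. By Lemma 8, some $\omega=O(\sqrt{d/W})$ bounds both $\mathbb E\,\omega_r(\sigma)$ and $\mathbb E\,\omega_r(\psi')$. Consider the following events.

**(E1)** The image under $\psi$ of $[p,p+W^{r+d+1}]$ contains no multiple of $B$, and the image of each window contains no multiple of $W^{r+1}$.

Counting the preimages of these multiples in one period shows that (E1) fails with probability at most $(A+1)/W$. When (E1) holds, all windows map into the correct block, and each anchor has a single *true* value of track $r$.

**(E2)** At every anchor, the mean score of the $W$ calls is at least $\sigma_r(p)-\tau/2$.

Given $p$ and $r$, the mean score at $p'$ has expectation $\sigma_r(p')$ and variance at most $1/W$. By Markov's inequality, (E2) fails with probability at most $(2A/\tau)(W^{-1/2}+\omega)$.

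**(E3)** For all anchors $p'\le p''$,
$$|\psi(p'')-\psi(p')-\lambda(p''-p')|\le\gamma(p''-p')+W^r.$$

We have $0\le\psi_r-\psi\le W^r$ and $(\psi_r)'=(\psi')_r$. So the left side is at most
$$W^r+\int_{p'}^{p''}|(\psi')_r(u)-\lambda|\,du.$$
Given $r$, the integral has expectation at most $\omega_r(\psi')(p''-p')$. Hence (E3) fails with probability at most $A^2\omega/\gamma$.

The three failure probabilities sum to $O(A^2H\sqrt{d/W}/\tau)$. By the choice of $W$, this is at most $\tau/4$. Assume from now on that all three events hold.

**The true tracks determine the answer.** Choose $\mu\in\mathcal M$ with $|\mu-1/\lambda|\le\gamma$. Let $z_t$ be the offset of $\psi(p+\mu\Delta_t)$ in the block.

Fix $t$ and $j$, and let $t'$ be $t$ with its first $j$ coordinates set to zero. The difference $\Delta=\Delta_t-\Delta_{t'}$ satisfies
$$0\le\Delta\le2HW^{r+j},\qquad|\Delta-t_j\bar v^jW^{r+j}|\le2HW^{r+j-1}.$$
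By (E3), $|z_t-z_{t'}-\Delta|\le4\gamma\Delta+W^r$. Combining these bounds gives
$$|z_t-z_{t'}-t_j\bar v^jW^{r+j}|\le W^{r+j}.$$

So $U^r_j(z_t)$ is within $1$ of $U^r_j(z_{t'})+t_j\bar v^j$. The latter numbers form an $i$-grid, because $t'$ depends only on $t_{j+1},\dots,t_d$. The true tracks therefore contain the values of $\Phi$ on an $i$-grid. By Lemma 7, every table consistent with them has the correct entry $i$.

**The score is preserved.** At each anchor, the margin of the true value is at least the mean score there. Let $b_*$ be the least of these mean scores.

If all winners are true, the expected score of step 4 is $\kappa\ge b_*$.

Otherwise, consider an anchor whose winner is false. Let $b$ be the margin of the true value there, and $b'$ the margin of the winner. The margins of two distinct values have sum at most $0$, so $b\le b'\le-b$. Hence $\kappa\le-b$, and the expected score is at least $-\kappa\ge b\ge b_*$.

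In both cases, (E2) shows that the expected score is at least $\sigma_r(p)-\tau/2$. Failure of one of the three events costs at most $2\cdot\tau/4$ in expectation. Since $\mathbb E\,\sigma_r(p)\ge\sigma_0$, the new reader has quality $\sigma_0-\tau$. ∎

## 3. The lower bound in terms of length

We construct a deletion channel and a small random *pool* of codeword positions. The answers to any $q$ queries to the channel output can be simulated from the bits in the pool. These bits must then carry information about every message bit.

The final counting step is that of Katz and Trevisan [KT00]. The pool plays a role similar to the universal trees used for parity games [JL17]. Multiscale random shifts were used for lower bounds in [AKO10, BCGLZZ21].

### 3.1 The channel

Put
$$H=\sum_{j=1}^{n+1}\frac1j,\qquad\eta=\frac{\delta}{8H},\qquad D=H+\frac1\eta.$$
For each integer $j\ge1$, let jumps of size $j$ occur as an independent Poisson process of rate $\eta/j^2$. Let $S(g)$ be the sum of the jumps up to time $g$, and put $X(g)=g+S(g)$. For positive integers $g,t$ put
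$$f_g(t)=\Pr[X(g)=t],\qquad\rho_g(t)=t\,f_g(t).$$

**Lemma 9.** For all $g\ge1$ and $1\le t\le n+1$, we have $\rho_g(t)\le D$.

*Proof.* For $|\theta|\le\pi$,
$$\sum_{j\ge1}\frac{1-\cos j\theta}{j^2}=\frac{\pi|\theta|}2-\frac{\theta^2}4\ge\frac{\pi|\theta|}4.$$
So the characteristic function of $S(g)$ has absolute value at most $e^{-g\eta\pi|\theta|/4}$. By Fourier inversion, every point probability of $S(g)$ is at most $1/(g\eta)$.

Differentiating the generating function of $S(g)$ gives, for $u\le n+1$,
$$u\Pr[S(g)=u]=\sum_{j=1}^u\frac{g\eta}{j}\Pr[S(g)=u-j]\le H.$$
Writing $t=g+u$, we get $tf_g(t)\le1/\eta+H$. ∎

Let $N=n+1-\lfloor\delta n\rfloor$. Up to time $N$, a jump larger than $n$ occurs with probability at most $2\eta$. The other jumps have expected sum at most $\delta n/4$. Thus $\Pr[X(N)\le n+1]\ge1/2$. Since $X(N)\ge N\ge(n+1)/2$, there is a value $t^*\le n+1$ with $\rho_N(t^*)\ge1/4$.

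The channel samples $X$ conditioned on $X(N)=t^*$ and outputs
$$y=\big(C(x)_{X(1)},\dots,C(x)_{X(N-1)}\big).$$
This always deletes exactly $\lfloor\delta n\rfloor$ bits.

### 3.2 The pool

We use the Poisson functional representation of Li and El Gamal [LE18], and include the short proof.

**Lemma 10.** Let $\mu\ll\nu$ be distributions on a finite set, put $R=\mu/\nu$, and let $Z_1,Z_2,\dots$ be independent samples from $\nu$. Using independent randomness, one can select an index $j$ with
$$Z_j\sim\mu,\qquad\mathbb E[j\mid Z_j=z]\le1+R(z).$$

*Proof.* Let $t_1<t_2<\cdots$ be a unit-rate Poisson process. Choose $j$ to minimize $t_j/R(Z_j)$, and call the minimum $\Theta$.

For each $z$ in the support of $\mu$, the values $t_l/R(z)$ with $Z_l=z$ form a Poisson process of rate $\mu(z)$. These processes are independent. So $Z_j\sim\mu$, and $\Theta$ is an independent exponential variable of mean $1$.

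Given $\Theta$ and $Z_j=z$, the other pairs $(t_l,Z_l)$ form the original Poisson process restricted to the region $t>\Theta R(Z)$. The expected number of them with $t_l<t_j=\Theta R(z)$ is at most $\Theta R(z)$. Average over $\Theta$. ∎

Put $h=\lfloor\log q\rfloor+1$. We grow a random forest whose nodes have integer positions. It starts with two roots, at positions $0$ and $t^*$.

In each of $h$ rounds, every existing node receives an infinite list of *right children* and an infinite list of *left children*. Each list is numbered $1,2,\dots$. A right child of a node at $a$ is placed at $a+t$, and a left child at $a-t$. The offsets $t\in[n+1]$ are independent, and each value $t$ has probability $1/(Ht)$.

The *weight* of a node is the product of the child numbers on its path from a root. We have
$$\sum_{\text{nodes}}\text{weight}^{-2}=2(1+\pi^2/3)^h\le2\cdot5^h.$$
So at most $2\cdot5^hJ^2$ nodes have weight at most $J$.

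**Lemma 11.** Let $Q\subseteq[N-1]$ have at most $q$ elements. One can randomly assign a node to each $p\in Q$ so that:

* the positions of the nodes have exactly the joint law of $(X(p))_{p\in Q}$ in the channel;
* each assigned node has expected weight at most $4D(4HD)^h$.

*Proof.* Assign the roots to the times $0$ and $N$. In each round, consider every interval $I$ between consecutive assigned times that contains an unassigned element of $Q$. Assign a node to the median such element. This splits $I$ into intervals $I'$ and $I''$. After $h$ rounds, all of $Q$ is assigned.

We now describe how the node is chosen. If $I$ has length $g$ and its endpoints have positions $a<b$, write $\rho(I)=\rho_g(b-a)$. Let $g',g''$ be the lengths of $I',I''$. By the Markov property, the new position $z\in(a,b)$ must have the law
$$\mu(z)=\frac{f_{g'}(z-a)f_{g''}(b-z)}{f_g(b-a)}=\frac{\rho(I')\rho(I'')}{\rho(I)}\Big(\frac1{z-a}+\frac1{b-z}\Big).$$

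Use the children born in the current round. By a fair coin, let $Z_j$ be the position of either the $j$-th right child of the left endpoint or the $j$-th left child of the right endpoint. These lists are used for no other interval. The $Z_j$ are independent, and for $a<z<b$ their law is
$$\nu(z)=\frac1{2H}\Big(\frac1{z-a}+\frac1{b-z}\Big).$$
Select an index $j_I$ by Lemma 10 and assign the corresponding child. This gives the required joint law. The likelihood ratio at the selected position is
$$R_I=\frac{2H\rho(I')\rho(I'')}{\rho(I)}.$$
Given the earlier rounds, $\mathbb E[1/R_I]\le\sum_z\nu(z)=1$.

Fix $p\in Q$. Let $[0,N]=I_1\supset\dots\supset I_l$ be the chain of intervals ending with the one that is split at $p$. Let $I_{l+1}$ be either half of $I_l$. The parent of the node assigned to $p$ is a root, or was assigned when an earlier interval of this chain was split. By induction, the node has weight at most $\prod_{e\le l}j_{I_e}$.

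The law of each step depends on the earlier steps only through the assigned positions. So, given all assigned positions, the indices $j_I$ are independent, with means at most $1+R_I$. By Lemma 9, the ratios telescope:
$$\prod_{e\le l}R_{I_e}\le\prod_{e\le l}2HD\,\frac{\rho(I_{e+1})}{\rho(I_e)}\le4D(2HD)^h.$$
Therefore
$$\mathbb E\prod_{e\le l}j_{I_e}\le\mathbb E\prod_{e\le l}R_{I_e}\Big(1+\frac1{R_{I_e}}\Big)\le4D(2HD)^h\cdot2^h.\qquad∎$$

*Proof of Theorem 2.* First suppose the decoder is non-adaptive. Put $J=8qD(4HD)^h/\varepsilon$, and let the pool consist of the nodes of weight at most $J$. Take $x$ uniform and independent of the forest $\mathcal F$. Let $Y$ list the bits of $C(x)$ at the pool positions that lie in $[n]$.

To predict $x_i$ from $(\mathcal F,Y)$, sample the decoder's query set and apply Lemma 11. The codeword bits at the assigned nodes have exactly the law of the decoder's answers. By Markov's inequality, all the assigned nodes lie in the pool except with probability $\varepsilon/2$. So we can predict $x_i$ with probability at least $1/2+\varepsilon/2$.

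By Fano's inequality, $I(x_i;Y\mid\mathcal F)\ge\varepsilon^2/2$. Since the message bits are independent,
$$k\varepsilon^2/2\le I(x;Y\mid\mathcal F)\le2\cdot5^hJ^2.$$
As $q\le2^h$ and $H\le D=O(\delta^{-1}\log n)$, this is the stated bound.

For an adaptive decoder, use the reduction of [KT00]. Guess all $q$ answers uniformly and make the queries that these answers would cause. Follow the decoder if the guess is right, and output a random bit otherwise. This decoder is non-adaptive and has advantage $\varepsilon2^{-q}$, which gives the factor $16^q$. ∎

## 4. A lower bound for every length

When $n$ is unrestricted, the channel cannot afford deletions at every scale. Following Gupta [Gup24], we put deletions only at scales chosen from the code, and show that every query pattern behaves like one from a bounded list. To get a list of size $2^{O(q^3)}$, we build patterns by merging clusters, and always move the smaller cluster.

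Put $m=q+1$ and $\alpha=2^{-C_3m}$, where $C_3$ is a sufficiently large integer depending on $\delta$ and $\varepsilon$. Since $k\le n$, we may assume $\delta n\ge2$.

### 4.1 Walks and patterns

A finite list of pairs $(\ell,w)$ of positive reals defines a walk
$$X(t)=t+(\text{sum of the jumps up to time }t).$$
Each pair independently produces jumps at Poisson rate $\ln(1/\alpha)/\ell$, with sizes uniform in $[0,w\ell]$. The *cost* of the list is $\ln(1/\alpha)\sum w$. The expected sum of the jumps up to time $t$ is at most $t$ times the cost.

Suppose the list contains a pair $(\ell,w)$ with $\ell\le t$. Then for every real random variable $\Delta$ independent of $X(t)$,
$$d_{TV}\big(X(t),X(t)+\Delta\big)\le\alpha+\frac{\mathbb E|\Delta|}{w\ell}.\tag{1}$$
Indeed, this pair produces a jump by time $t$ with probability at least $1-\alpha$. Condition on everything except the size of its first jump, which is uniform in $[0,w\ell]$.

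We work with functions of $(x,u)\in\{0,1\}^k\times\mathbb R/n\mathbb Z$. Norms use the uniform probability measure on both variables. The bracket $\langle a,b\rangle=\mathbb E_u[ab]$ averages only over $u$, so it is a function of $x$. Define
$$T_ga(x,u)=\mathbb E\,a(x,u+X(g)),$$
and note that $T_gT_{g'}=T_{g+g'}$.

For $b\in\{0,1\}$, let $\chi_b$ be the indicator of $C(x)_{\lfloor u\rfloor}=b$, with indices modulo $n$. Let $\chi_*$ be the indicator of $u\in[0,\delta n/4)$.

A *pattern of size $r$* is a sequence $P=(b_1,g_1,b_2,\dots,g_{r-1},b_r)$, with labels $b_j\in\{0,1,*\}$ and real *gaps* $g_j\ge1$. Treating each $\chi_b$ as a multiplication operator, put
$$A_P=\chi_{b_1}T_{g_1}\chi_{b_2}\cdots T_{g_{r-1}}\chi_{b_r},\qquad t_P=\langle1,A_P1\rangle.$$
Thus $t_P(x)$ is the probability that the walk, started at a uniform point, sees the prescribed labels.

**Proposition 12.** There are a list of cost at most $\alpha$ and a set of at most $m\alpha^{-48m^2}$ *standard* patterns with the following property. For every pattern $P$ of size at most $m$, some standard pattern $P'$ satisfies $\mathbb E_x|t_P-t_{P'}|=O(m^2\alpha)$. The implied constant is absolute.

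*Proof of Theorem 4.* Use the walk of the proposition. Choose $\theta$ uniformly in $[0,\delta n/4)$, and put
$$y_p=C(x)_{\lfloor\theta+X(p)\rfloor}\qquad(1\le p\le n-\lfloor\delta n\rfloor).$$
Except with probability $4\alpha/\delta\le\varepsilon/2$, the jumps sum to at most $\delta n/4$, and then $y$ is a subsequence of $C(x)$. Consequently, for every $i$,
$$\mathbb E_x\big[(2x_i-1)\Pr[\text{the decoder outputs }1\text{ on index }i\mid x]\big]\ge\varepsilon/2.$$

For fixed coins, the decoder is a decision tree with at most $2^q$ leaves. The probability of reaching a given leaf is $(4/\delta)t_P(x)$. Here $P$ has the label $*$ at time $0$, followed by the queries and answers of the leaf in order of position.

So for each $i$ there is a pattern $P$ with
$$\mathbb E_x[(2x_i-1)t_P]\ge2\beta,\qquad\text{where }\beta=\varepsilon\delta2^{-q}/16.$$
For large $C_3$, the proposition gives a standard pattern with correlation at least $\beta$. The functions $2x_i-1$ are orthonormal. By Bessel's inequality, one standard pattern can serve at most $\beta^{-2}$ indices. Hence $k\le\beta^{-2}m\alpha^{-48m^2}=2^{O_{\delta,\varepsilon}(q^3)}$. ∎

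The rest of the section proves Proposition 12.

### 4.2 The standard patterns

Put $w_r=\alpha^{72r^2}$ and $\Lambda=\alpha^{-2}/w_m$. For $r=1,\dots,m$ in turn, we define the set $\mathcal S_r$ of standard patterns of size $r$. Each standard pattern $P$ contributes some pairs to the list, and has a finite set $G(P)$ of allowed gaps.

The set $\mathcal S_1$ consists of the three labels. For $r\ge2$, the set $\mathcal S_r$ consists of the patterns $(P',g,P'')$ of size $r$ in which $P'$ and $P''$ are standard and $g$ is an allowed gap of the one of smaller size. In a tie, regard $P''$ as the smaller.

For $P\in\mathcal S_r$, proceed as follows.

1. Let $f_P$ be the function $A_P1$, computed using only the pairs contributed by patterns of size less than $r$. Expand it in a Fourier series in $u$. A frequency $\xi\ne0$ has *wavelength* $1/|\xi|$ and *energy* $\mathbb E_x|\widehat{f_P}(x,\xi)|^2$. The total energy is at most $1$.

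2. Let $s_P$ be the largest gap of $P$, or $1$ if $r=1$. Choose a set $E(P)\ni s_P$ of at most $\alpha^{-2}+1$ positive reals, such that every interval of wavelengths disjoint from $E(P)$ has energy at most $\alpha^2$. To do so, scan the wavelengths in decreasing order, and mark one whenever the energy since the last mark exceeds $\alpha^2$.

3. Put
$$N(P)=[s_P,\infty)\cap\bigcup_{s\in E(P)}[s/\Lambda,\Lambda s].$$
Write $N(P)$ as a union of at most $\alpha^{-3}$ intervals $[\ell,\ell']$ with $\ell'\le2\ell$. This is possible because $\log\Lambda=O(m^2\log(1/\alpha))$.

4. For each of these intervals, add the pair $(\ell,w_r)$ to the list. Add to $G(P)$ the points $\ell(1+j\alpha w_r)$, for integers $0\le j<1/(\alpha w_r)$.

**Size.** We have $|G(P)|\le\alpha^{-72r^2-4}$. We claim that $|\mathcal S_r|\le\alpha^{-48r^2}$. This is clear for $r=1$. Since $\min(r_1,r_2)^2\le r_1r_2$, induction gives
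$$|\mathcal S_r|\le\sum_{r_1+r_2=r}\alpha^{-48r_1^2-48r_2^2-72r_1r_2-4}\le m\alpha^{20}\alpha^{-48r^2}\le\alpha^{-48r^2}.$$

**Cost.** The pairs contributed by all patterns of size at least $r$ have total cost at most
$$m\ln(1/\alpha)\,\alpha^{24r^2-3}\le\alpha^{1+18r^2}.\tag{2}$$
In particular, the whole list has cost at most $\alpha$, and $\mathbb EX(t)\le2t$. From now on, $T_g$ and $A_P$ refer to the whole list.

**Later pairs have little effect.** Let $P\in\mathcal S_r$. Each gap $g$ of $P$ is an allowed gap of a standard pattern of size at most $r/2$. So the list used to define $f_P$ contains a pair $(\ell,w)$ with $g/2\le\ell\le g$ and $w\ge\alpha^{18r^2}$. By (1) and (2), adding the later pairs changes the law of $X(g)$ by at most $3\alpha$ in total variation. Therefore
$$\|A_P1-f_P\|_\infty\le3m\alpha.\tag{3}$$

**Rounding.** Every $g\in N(P)$ can be rounded down to some $g'\in G(P)$ with
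$$d_{TV}(X(g),X(g'))\le3\alpha.\tag{4}$$
Indeed, if $g\in[\ell,\ell']$, choose $g'$ with $\ell\le g'\le g\le g'+\alpha w_r\ell$. Then apply (1) to the independent increment $X(g)-X(g')$.

### 4.3 Moving a cluster

Let $P\in\mathcal S_r$, and suppose $g\ge s_P$ but $g\notin N(P)$. Let $s$ be the largest element of $E(P)$ that is at most $g$, and put $g_0=\Lambda s$. Then $s\ge s_P$, $g_0\in N(P)$ and $g_0<g$. Moreover, the interval $(s,\Lambda g)$ is disjoint from $E(P)$.

Call a $[0,1]$-valued function $a$ *smooth* if, for all $x,u,\Delta$,
$$|a(x,u+\Delta)-a(x,u)|\le\alpha+2\alpha^2|\Delta|/s.$$
Every $T_t$ and every adjoint $T_t^*$ preserves smoothness.

The list contains a pair $(\ell,w_r)$ with $g_0/2\le\ell\le g_0$, and this pair has $w_r\ell\ge\alpha^{-2}s/2$. So by (1), when $t\ge g_0$, both $T_t$ and $T_t^*$ map every $[0,1]$-valued function to a smooth one.

**Lemma 13.** Put $h=g-g_0$. For smooth $a$ and $b$,
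$$\mathbb E_x\big|\langle a,T_hA_Pb\rangle-\langle a,A_PT_hb\rangle\big|=O(m\alpha).$$

*Proof.* Write $\approx$ for equality up to $O(m\alpha)$ in $L^1(x)$. Decompose $f_P=\phi+\phi_1+\phi_2$, where:

* $\phi$ contains the constant term and the wavelengths at least $\Lambda g$;
* $\phi_1$ contains the wavelengths in $(s,\Lambda g)$;
* $\phi_2$ contains the wavelengths at most $s$.

Each part has $L^2$ norm at most $1$, and $\|\phi_1\|_2\le\alpha$. We first show that all smooth $a,b$ satisfy
$$\langle a,A_Pb\rangle\approx\langle ab,\phi\rangle.\tag{5}$$

The gaps of $P$ sum to at most $ms$. So the walk travels an expected distance of at most $2ms$ across $P$, and smoothness gives
$$\|A_Pb-b\,A_P1\|_\infty\le\alpha+4m\alpha^2.$$
Together with (3), this shows $\langle a,A_Pb\rangle\approx\langle ab,f_P\rangle$.

The term $\langle ab,\phi_1\rangle$ has $L^1$ norm at most $\alpha$. For the remaining term, let $V$ be averaging in $u$ over a centred interval of length $s/\alpha$. Smoothness gives $\|V(ab)-ab\|_\infty\le4\alpha$. The Fourier multiplier of $V$ gives $\|V\phi_2\|_2\le\alpha$. Since $V$ is self-adjoint,
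$$\langle ab,\phi_2\rangle\approx\langle ab,V\phi_2\rangle\approx0.$$
This proves (5).

Now apply (5) to the pairs $(T_h^*a,b)$ and $(a,T_hb)$. This gives
$$\langle a,T_hA_Pb\rangle\approx\langle a,T_h(b\phi)\rangle,\qquad\langle a,A_PT_hb\rangle\approx\langle a,\phi\,T_hb\rangle.$$
The two right sides differ in $L^1(x)$ by at most
$$\mathbb E\,\|\phi(\cdot+X(h))-\phi\|_2\le\frac{2\pi\,\mathbb EX(h)}{\Lambda g}\le\frac{4\pi}{\Lambda}=O(\alpha).\qquad∎$$

### 4.4 Proof of Proposition 12

The bounds on size and cost were proved in Section 4.2. Take any pattern $Q$ of size at most $m$. We modify $Q$ while maintaining a partition of it into consecutive *clusters* with two properties:

* every cluster is a standard pattern;
* every gap inside a cluster is at most every gap between clusters.

Initially each label is its own cluster. At each step, let $g$ be a smallest gap between clusters, and let $P$ be the smaller of the two adjacent clusters. Then $g\ge s_P$.

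Suppose first that $g\notin N(P)$, and take $g_0$ and $h$ from Section 4.3. Replace $g$ by $g_0$. If there is a gap on the other side of $P$, increase it by $h$. We claim that this changes $t_Q$ by $O(m\alpha)$ in $L^1(x)$.

If $P$ lies to the right of $g$, then the values of $t_Q$ before and after the change have the form
$$\langle a,T_hA_Pb\rangle\qquad\text{and}\qquad\langle a,A_PT_hb\rangle.$$
Here $a$ is $T_{g_0}^*$ applied to a $[0,1]$-valued function. The function $b$ is either $1$, or $T_{g'}$ applied to a $[0,1]$-valued function, where $g'\ge g$ is the next gap. So $a$ and $b$ are smooth, and Lemma 13 proves the claim.

If $P$ lies to the left of $g$, the same two expressions occur in the opposite order. Now $b$ is smoothed by $T_{g_0}$, while $a$ is either $1$ or smoothed by $T_{g'}^*$ for the preceding gap $g'\ge g$. Lemma 13 applies again.

In every case, the chosen gap now lies in $N(P)$. Round it down to $G(P)$. By (4), this changes $t_Q$ by at most $3\alpha$. Then merge the two clusters.

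The merged cluster is standard by definition. Its new internal gap is at most $g$, and no remaining gap between clusters has decreased. So both properties are preserved.

After fewer than $m$ steps the whole pattern is standard, and the total change is $O(m^2\alpha)$. ∎

## 5. What remains open

Theorem 1 needs superpolynomial length. We do not know whether polynomial length allows $k^{o(1)}$ non-adaptive queries. At unrestricted length, the non-adaptive locality lies between $\Omega((\log k)^{1/3})$ and $2^{O(\sqrt{\log k\log\log k})}$. For adaptive decoders, the exponent in $(\log k)^{\Theta(1)}$ is not determined.
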